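\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ts}{\widetilde{s}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
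\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Invariance of plurigenera over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Siu's theorem on the invariance of plurigenera for varieties of general type in unramified mixed characteristic. If $X$ is smooth and projective over $W(k)$, of general type and of relative dimension at most $p-3$, then every $m$-canonical form on the special fiber lifts to $X$, for every $m\ge 2$. We first lift the form, up to an arbitrarily small power of $p$, to a graded perfectoid cover of the canonical ring. We then descend by means of a vanishing theorem for cup products in $p$-adic cohomology. No minimal model program in positive or mixed characteristic is used.
\end{abstract}

\maketitle
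\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$, and set $W=W(k)$ and $K=W[1/p]$. Ishizuka and Yoshikawa \cite{IY25} introduced graded perfectoid rings in order to carry perfectoid methods from local algebra to projective geometry. They have since studied global splitting conditions and vanishing theorems from this viewpoint \cite{IY26a,IY26b}.

The basic graded ring of a smooth projective variety $V$ is its canonical ring, whose Hilbert function is given by the plurigenera $P_m(V)=h^0(V,\omega_V^m)$. Siu proved that plurigenera are constant in smooth complex projective families, first for varieties of general type \cite{Siu98} and then in general \cite{Siu02}. In positive and mixed characteristic they can jump \cite{KU,Suh}, and for pairs even asymptotic versions of the statement fail \cite{Bri20,Kol22}.

In this paper, we show that Siu's first theorem holds over an unramified base, for $m\ge2$, under a linear bound on the dimension.

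\begin{theoremA}[Theorem \ref{main}]\label{A}
Let $X$ be a smooth projective $W$-scheme with geometrically connected fibers of dimension $n$. Assume that $p\ge n+3$ and that $X_k$ or $X_K$ is of general type. Then for every $m\ge2$ the restriction map
\[
H^0(X,\omega_{X/W}^m)\longrightarrow H^0(X_k,\omega_{X_k}^m)
\]
is surjective. In particular, $P_m(X_k)=P_m(X_K)$.
\end{theoremA}

The bound on $p$ does not depend on $m$, on the volume, or on the singularities of the canonical model.

For the proof we may assume that $k$ is algebraically closed. We write $\omega=\omega_{X/W}$ and normalize the valuation of $\Kb$ by $v(p)=1$. The argument passes through the following notion.

\begin{definition}\label{def-lift}
Let $s\in H^0(X_k,\omega^m)$, let $\lambda\in\cO_{\Kb}$, and let $W'$ be the ring of integers of $K(\lambda)$. We say that $\lambda s$ \emph{lifts to a finite cover} if there exist a finite surjection $\pi\colon X_1\to X_{W'}$ from a normal integral scheme and a section $s^+\in H^0(X_1,\pi^*\omega^m)$ with $s^+\equiv\lambda\pi^*s \bmod p$.
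\end{definition}

Choose compatible $p$-power roots of $\omega$ on the absolute integral closure $X^+$. The gradedwise completion of $\bigoplus_{j\in\Z[1/p]_{\ge0}}H^0(X^+,\omega^j)$ is a graded perfectoid ring by \cite[Theorem A]{IY25}. Definition \ref{def-lift} asks that $\lambda s$ come from this ring. The first half of the proof shows that this is almost always the case, for every prime $p$.

\begin{theoremA}[Theorem \ref{cover}]\label{B}
Assume that $X_K$ is of general type. For every $m\ge1$, $s\in H^0(X_k,\omega^m)$ and $\lambda\in\cO_{\Kb}$ with $v(\lambda)>0$, the form $\lambda s$ lifts to a finite cover.
\end{theoremA}

The second half is a descent theorem, valid in every Kodaira dimension.

\begin{theoremA}[Theorem \ref{descent}]\label{C}
Let $m\ge2$ and $s\in H^0(X_k,\omega^m)$. If $\lambda s$ lifts to a finite cover for some $\lambda\in\cO_{\Kb}$ with
\[
v(\lambda)+\frac{n+1}{p-1}<1,
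\]
then $s$ lifts to $X$.
\end{theoremA}

We do not assume that the canonical ring of $X$ is finitely generated. To prove Theorem \ref{B}, we construct polynomials over that ring almost all of whose roots are $p$-adically close to $s$. At every other valuation, a majority of the roots still lie close together, and this majority defines the required function modulo $p$.

To prove Theorem \ref{C}, we multiply the obstruction to lifting $s$ by a Hodge--Tate class with coefficients in $\omega^{-1}$. This multiplication is injective up to $p^{n/(p-1)}$. On the other hand, the negativity of $\omega^{-1}$ controls the position of the Hodge--Tate class in the perverse filtration of a pluricanonical map. The positivity of $\omega^{m-1}$ then forces the product to vanish.

\begin{remark}
If $\omega$ is ample, Theorem \ref{A} follows from the vanishing theorem of Deligne, Illusie and Raynaud \cite{DI}. The closest other results concern large and divisible $m$ for surfaces \cite{EH,BBS} and for certain threefolds \cite{Bri22}. Those works use the minimal model program and allow ramified bases. We do not prove Theorem \ref{A} for varieties that are not of general type, and we do not claim that its bound is optimal.

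Several ingredients are due to others. Lemma \ref{lift} is a form of the lifting theorem in \cite[\S7]{BMP23}, and Proposition \ref{volume} runs the induction of Siu and P\u{a}un \cite{Siu98,Pau} with it. Proposition \ref{vanishing} is a twisted, global form of the relation between perverse sheaves and Cohen--Macaulayness found by Bhatt and Lurie (see \cite[\S3]{Bha}). Proposition \ref{HT} combines \cite{BMS} with the antisymmetrization argument of \cite{DI}.
\end{remark}

\subsection*{Structure of this paper}
Section 2 states the results that we quote. In Section 3, we prove Theorem \ref{B}. Section 4 contains the vanishing theorem for cup products and is independent of Section 3. In Section 5, we prove Theorems \ref{C} and \ref{A}.

\section{Preliminaries}

\subsection{Notation and terminology}
\begin{enumerate}
\item[(a)] Until Theorem \ref{main}, the field $k$ is algebraically closed. We write $\C$ for the completion of $\Kb$, $\zeta_p$ for a primitive $p$-th root of unity, and $p^t$ for an element of $\Kb$ of valuation $t\in\Q$. \emph{Almost zero} means killed by $p^t$ for all $t>0$.
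\item[(b)] $X$ is a connected smooth projective $W$-scheme of relative dimension $n\ge1$, with canonical divisor $K_X$. We set $R=\bigoplus_{j\ge0}R_j$, where $R_j=H^0(X,\omega^j)$.
\item[(c)] A \emph{finite cover} is a finite surjection from a normal integral scheme. The absolute integral closure of an integral scheme $Z$ is denoted by $Z^+$.
\item[(d)] For a $W$-scheme $Z$, we set $H^i_{(p)}(Z,-)=H^i(R\Gamma_{(p)}R\Gamma(Z,-))$. Bigness refers to the generic fiber.
\item[(e)] For $Y$ of finite type over $\Kb$, we write $Y^{\ad}$ for the \'etale site of the adic space of $Y_{\C}$. We pull back \'etale sheaves from $Y$ without changing notation. The stalk of $\cO^+/p^r$ at a geometric point $\mathrm{Spa}(C',C'^+)$ is $C'^+/p^r$. In particular, this sheaf is compatible with pullback.
\end{enumerate}

\subsection{Finite covers}

\begin{theorem}[{\cite[Theorems 1.3 and 1.11]{Bha}}]\label{bhatt}
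\leavevmode
\begin{enumerate}
\item Let $Z$ be an integral projective flat $W$-scheme of relative dimension $d$, and let $L$ be a big and semiample line bundle. Then $H^i(Z^+,L^{-1}/p^r)=0$ for $i<d$ and $r\ge1$. Hence $H^i_{(p)}(Z^+,L^{-1})=0$ for $i\le d$.
\item Let $Z\to\Spec B$ be a proper morphism of $p$-torsion-free Noetherian schemes. Every element of $H^0(Z,\cO/p)$ lifts to a global function after pullback along a finite surjection.
\end{enumerate}
\end{theorem}

Let $Z$ be a normal integral projective $W$-scheme, possibly defined over $k$, and let $H$ be a $\Q$-Cartier $\Q$-divisor on $Z$. Set
\[
B^0(Z,H)=\bigcap_{\pi\colon Z_1\to Z}\Tr H^0(Z_1,\omega_{Z_1}(\pi^*H)),
\]
where $\pi$ runs over the finite covers such that $\pi^*H$ is Cartier. This is a module of rational sections of $\omega_Z$, and it increases with $H$. By \cite[\S4]{BMP23}, it does not change when $H$ is pulled back to a projective birational model. Moreover, if $H\le L$ with $L$ Cartier, then $B^0(Z,H)\subseteq H^0(Z,\omega_Z(L))$ is the annihilator, under duality, of the kernel of
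\[
H^{\dim Z}_{(p)}(Z,\cO(-L))\longrightarrow H^{\dim Z}_{(p)}(Z^+,\cO(-H)).
\]

\begin{theorem}\label{test}
Let $Z$ be a normal integral projective flat $W$-scheme.
\begin{enumerate}
\item Let $\Xi$ be a $\Q$-Cartier $\Q$-divisor, $\Lambda$ an ample Cartier divisor, and $\mu\colon\widetilde Z\to Z_K$ a log resolution of $(Z_K,\Xi)$. For $j\gg0$, the module $B^0(Z,\Xi+j\Lambda)$ generates the sheaf $\mu_*\omega_{\widetilde Z}(\lceil\mu^*(\Xi+j\Lambda)\rceil)$ on $Z_K$.
\item Assume that $Z$ is regular. Let $L$ be a big Cartier divisor and $x$ a closed point. Suppose that for every $\varepsilon>0$ some multiple $dL$, $d>0$, has a section of order at most $\varepsilon d$ at $x$. Then, for every ample $\Q$-divisor $A$, the stable base locus of $L+A$ does not contain $x$.
\end{enumerate}
\end{theorem}

In (1), the module $B^0$ generates a twist of the $+$-test module of Hacon, Lamarche and Schwede \cite{HLS}, and this agrees with the multiplier module after inverting $p$ by \cite{BMP24}. Part (2) is the description of the diminished base locus in \cite{HLS}.

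\begin{lemma}\label{lift}
Let $P$ be a connected smooth projective $W$-scheme, $S\subset P$ a regular prime divisor, and $L$ a divisor whose support does not contain $S$. Let $\mu\colon P'\to P$ be a projective birational morphism with $P'$ normal, and let $S'$ be the normalized strict transform of $S$. Suppose that $\mu^*L=H+E$, where $H$ is a big and semiample $\Q$-Cartier $\Q$-divisor and $E\ge0$ does not contain the strict transform of $S$. Then $B^0(S',H|_{S'})$ lies in the image of
\[
H^0(P,\omega_P(S+L))\longrightarrow H^0(S,\omega_S(L)).
\]
\end{lemma}

\begin{proof}
Set $d=\dim S$. By duality, the image in question is the annihilator of the image of the first map in
\[
H^d_{(p)}(P,\cO(-L))\longrightarrow H^d_{(p)}(S,\cO(-L))\longrightarrow H^d_{(p)}(S'^+,\cO(-H)).
\]
The module $B^0(S',H|_{S'})$ annihilates the kernel of the second map. The composite factors through $H^d_{(p)}(P'^+,\cO(-H))$, which is zero by Theorem \ref{bhatt}(1).
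\end{proof}

\subsection{The sheaf $\cO^+/p$}

\begin{theorem}[{\cite[Theorem 3.13]{Sch13}}]\label{primitive}
Let $f\colon Z\to Y$ be a proper morphism of $\Kb$-schemes of finite type, and let $\mathcal F$ be a constructible $\F_p$-sheaf on $Z$. Then
\[
Rf_*\mathcal F\otimes\cO^+/p\longrightarrow Rf^{\ad}_*(\mathcal F\otimes\cO^+/p)
\]
is an almost isomorphism.
\end{theorem}

\begin{theorem}[{\cite{Zav}}]\label{acoh}
Let $\mathfrak Y$ be a quasi-compact admissible formal $\cO_{\C}$-scheme with generic fiber of dimension $d$. Let $\mathcal F$ be a Zariski-constructible $\F_p$-sheaf on the generic fiber, and let $\nu$ be the specialization map. The sheaves $R^j\nu_*(\mathcal F\otimes\cO^+/p)$ are quasi-coherent and almost coherent on $\mathfrak Y/p$, and they are almost zero for $j>d$. Moreover, for every $\varepsilon>0$, an almost coherent sheaf on $\mathfrak Y/p$ receives a map from a finitely presented sheaf with kernel and cokernel killed by $p^\varepsilon$.
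\end{theorem}

\section{Lifting to finite covers}

There is no restriction on $p$ in this section.

\subsection{The canonical volume}

\begin{proposition}\label{volume}
We have $\vol(K_{X_k})=\vol(K_{X_K})$.
\end{proposition}

\begin{proof}
The inequality $\ge$ is semicontinuity, so we may assume that $X_k$ is of general type. Fix $m\ge1$. Choose an ample divisor $A$ on $X$ such that all sections of $A$ on $X_k$ lift to $X$ and such that, for $0\le j<m$, the divisor $jK_X+A$ is very ample and
\begin{equation}\label{allstable}
B^0(X_k,jK_X+A)=H^0(X_k,(j+1)K_X+A).
\end{equation}
This is possible. Indeed, $B^0=H^0$ for a high multiple of an ample divisor on the smooth variety $X_k$ by \cite[\S5]{BMP23}, and $B^0$ is stable under multiplication by sections. We take $A$ to be a still higher multiple, so that the relevant multiplication maps are surjective.

We claim that if $\sigma$ is a product of $q$ nonzero elements of $H^0(X_k,\omega^m)$ and $0\le j\le m$, then every element of $\sigma H^0(X_k,jK_X+A)$ lifts to $X$. This holds for $(q,j)=(0,0)$, and the case $(q,m)$ implies the case $(q+1,0)$.

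Suppose that the claim holds for $\sigma$ and some $j<m$, and set $L=(qm+j)K_X+A$. Let $\mu\colon X'\to X$ be the normalized blow-up of the base ideal of the lifts of a basis. Write $\mu^*L=H+E$, where $H$ is the free part. The base ideal restricts on $X_k$ to the invertible ideal of $\dv\sigma$. Hence the strict transform of $X_k$ is $X_k$ itself, and $E|_{X_k}=\dv\sigma$. The morphism defined by $H$ embeds this strict transform, so its image has relative dimension $n$ and $H$ is big. By Lemma \ref{lift} with $S=X_k$ and by \eqref{allstable}, the claim holds for $\sigma$ and $j+1$.

Let $V_q\subseteq H^0(X_k,\omega^{qm})$ be the span of all such $\sigma$. The claim gives $\dim V_q\le h^0(X_K,qmK_X+A)$. Therefore
\[
\vol(K_{X_K})\ge\limsup_{q\to\infty}\frac{n!\dim V_q}{(qm)^n}.
\]
As $m\to\infty$, the right-hand side tends to $\vol(K_{X_k})$ by Fujita approximation \cite[Theorem 3.3]{LM}.
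\end{proof}

\subsection{Polynomials with most roots close to $s$}

For the rest of this section, we assume that $X_K$ is of general type, and we fix $m\ge1$ and $s\in H^0(X_k,\omega^m)$. A \emph{local lift} of $s$ is a section $\ts$ of $\omega^m$, on an open subset meeting $X_k$, which reduces to $s$.

The ring $R$ is the ring of functions on $\Spec_X\bigoplus_{j\ge0}\omega^j$. Let $F$ be the function field of this scheme, and let $w$ be the valuation of $F$ given by its special fiber. Let $T$ be a variable of degree $m$.

\begin{construction}
Let $\mathcal V\subset(\omega^m\oplus\cO_XT)[1/p]$ be generated locally by $\omega^m$ and $U=(T-\ts)/p$. It does not depend on the local lifts, and it is an extension
\[
0\longrightarrow\omega^m\longrightarrow\mathcal V\longrightarrow\cO_X\longrightarrow0.
\]
Let $\rho\colon P=\mathbb P(\mathcal V)\to X$ be the projective bundle, with tautological divisor $\xi$. Let $S\cong X$ be the section given by the quotient $\cO_X$. We have
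\[
K_P+S\sim\rho^*K_X-\xi,\qquad \xi|_S\sim0.
\]
A section of $d\xi$ is locally a polynomial $\sum_{j=0}^dc_jU^{d-j}$ with $c_j\in\omega^{jm}$. Its restriction to $S$ is $c_0$, and its order along $S$ is the least $j$ with $c_j\ne0$. The element $T$ is a global section of $\xi$, and $T|_S=p$. We fix an effective ample divisor $A$ on $X$ such that $\xi+\rho^*A$ is ample.
\end{construction}

\begin{lemma}\label{base}
For every rational $\varepsilon>0$, the stable base locus of $\xi+\varepsilon\rho^*A$ is disjoint from $S$.
\end{lemma}

\begin{proof}
Since $\mathcal V$ splits on $X_K$, the free $W$-module $H^0(P,d\xi)$ has rank $\sum_{j\le d}P_{jm}(X_K)$. In particular, $\xi$ is big. Fix $0<\eta<1$. The sections of $d\xi$ on $P_k$ which have order greater than $\eta d$ along $S_k$ form a space of dimension at most $\sum_{\eta d<j\le d}P_{jm}(X_k)$. By Proposition \ref{volume}, this bound is $1-\eta^{n+1}+o(1)$ times the rank above.

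Thus, for $d\gg0$, some section of $d\xi$ on $P$ has a reduction of order $j\le\eta d$ along $S_k$. Its first nonzero coefficient is a section of $\omega^{jm}$ on $X_k$. This coefficient has multiplicity at most $Cj$ at every point, where $C$ depends only on $X_k$ and $m$. Hence the section has order at most $(1+C)\eta d$ at every closed point of $S$. Now apply Theorem \ref{test}(2) to small multiples of $\xi+\rho^*A$.
\end{proof}

The point of the next proposition is that the leading coefficients $h_i$ do not depend on the degree $d$.

\begin{proposition}\label{poly}
There exist an integer $c>0$, nonzero elements $h_1,\dots,h_l\in R_c$ and a constant $C\ge0$ such that $F$ is finite over $K(h_1,\dots,h_l)$ and the following hold.
\begin{enumerate}
\item For all $i$ and $d\ge1$, there is a homogeneous polynomial $Q_i\in R[T]$, of degree $d$ in $T$ and with leading coefficient $h_i$, such that $p^{-d}Q_i(\ts+pU)$ has regular coefficients for every local lift $\ts$.
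\item Let $v$ be a real valuation of $F$ extending that of $K$. Then every $b\in R_e$ satisfies
\[
v(b)\ge\frac ec\Bigl(\min_iv(h_i)-C\Bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. The elements $h_i$.}
By \cite{BCHM}, the ring $R[1/p]$ is finitely generated. Choose a multiple $N$ of $m$ such that $R_N$ generates its $N$-th Veronese subring. Let $a\colon Z\to X$ be the normalized blow-up of the base ideal of $R_N$, and let $D$ be the Cartier divisor on $Z$ defined by this ideal. Let $f\colon Z\to\cY$ be the Stein factorization of the morphism given by $R_N$. Then $f$ is birational and
\[
a^*K_X-\tfrac1ND=f^*\Xi_0,
\]
where $N\Xi_0$ is ample and Cartier. The generic fiber $\cY_K$ is the canonical model of $X_K$. It has canonical singularities, and $\Xi_0$ restricts to its canonical divisor.

Since $f^*\Xi_0$ is big, there are effective Cartier divisors $G$ on $Z$ and $\Gamma$ on $\cY$ such that $a^*A+G=f^*\Gamma$ and $\Gamma$ is linearly equivalent to a multiple of $N\Xi_0$. Fix a rational $\delta>0$ such that $(\cY_K,\delta\Gamma)$ is klt. Let $c$ be a large multiple of $N$, and set
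\[
\Xi=(c-1)\Xi_0-\delta\Gamma.
\]
Then $\Xi$ is ample. By Theorem \ref{test}(1) and the klt condition, $B^0(\cY,\Xi)$ generates the line bundle $\cO(cK_{\cY_K})$. Since $f^*\Xi\le(c-1)a^*K_X$, we may regard $B^0(\cY,\Xi)$ as a submodule of $R_c$. Choose nonzero $h_1,\dots,h_l\in pB^0(\cY,\Xi)$ with no common zero on $\cY_K$. Then $R[1/p]$ is finite over $K[h_1,\dots,h_l]$, which gives the assertion on $F$.

\smallskip
\textbf{Step 2. Proof of (1).}
Set $L=(d+1)\xi+(c-1)\rho^*K_X$, where $\xi$ is represented by a divisor restricting to zero on $S$. Then $K_P+S+L\sim d\xi+c\rho^*K_X$. Take a sufficiently high normal birational model $P'$ of $P$ which dominates $P\times_XZ$, and let $S'$ be the normalized strict transform of $S$. We omit pullbacks from the notation. On $P'$ there are decompositions
\[
d\xi+\delta A=H_1+E_1,\qquad \xi=H_2+E_2,\qquad (c-1)K_X-\delta A=H_3+E_3,
\]
with $H_j$ semiample and $E_j\ge0$, obtained as follows.
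\begin{itemize}
\item By Lemma \ref{base}, we can take $E_1$ disjoint from the strict transform of $S$.
\item For the second, we use the system of sections of $(N/m)\xi$ spanned by $T^{N/m}$ and $R_N$. It defines a generically finite map, so $H_2$ is big. The sections in $R_N$ vanish on $S$, so $E_2|_{S'}=\dv p$.
\item We take $H_3=f^*\Xi$ and $E_3=\frac{c-1}ND+\delta G$.
\end{itemize}
The three left-hand sides add up to $L$. The divisor $H=H_1+H_2+H_3$ is big and semiample, and
\[
H|_{S'}=(c-1)f^*\Xi_0-\delta G-\dv p\ \ge\ f^*\Xi-\dv p.
\]
Hence $h_i\in B^0(S',H|_{S'})$. By Lemma \ref{lift}, $h_i$ extends to a section of $d\xi+c\rho^*K_X$ on $P$. Let $Q_i$ be $p^d$ times this section. As $pU=T-\ts$, it is a polynomial in $T$ with coefficients in $R$ and leading coefficient $h_i$.

\smallskip
\textbf{Step 3. Proof of (2).}
Let $g\in F$ be a local generator of $a^*\omega^N(-D)$ at the center of $v$ on $Z$. Choose $C_1$ such that the vertical part of $D$ is at most $C_1\dv p$. For $b\in R_e$, the function $b^N/g^e$ has no horizontal pole near the center, by the choice of $N$. Hence $v(b)\ge e(v(g)-C_1)/N$. The $h_i$ generate $a^*\omega^c(-\frac cND)$ on $Z_K$. So there is a constant $C_2$, independent of $v$, such that $\min_iv(h_i)\le\frac cNv(g)+C_2$. These two inequalities give (2).
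\end{proof}

\subsection{The majority of the roots}

We use the following consequence of Gauss's lemma.
\begin{itemize}
\item[$(*)$] If all coefficients of a monic polynomial over a real-valued field have valuation at least $-t$, then at most $t/\varepsilon$ of its roots have valuation less than $-\varepsilon$.
\end{itemize}
Roots are always counted with multiplicity.

\begin{theorem}\label{cover}
If $\lambda\in\cO_{\Kb}$ and $v(\lambda)>0$, then $\lambda s$ lifts to a finite cover.
\end{theorem}

\begin{proof}
We may assume $\lambda\ne0$. Set $\varepsilon=v(\lambda)$. With the notation of Proposition \ref{poly}, choose $d$ such that $\varepsilon d>8C$ and $\varepsilon d>4w(h_i)$ for all $i$. Take the corresponding polynomials $Q_i$. Let $F_1$ be a finite extension of $F(\lambda)$ containing the roots $r_{i1},\dots,r_{id}$ of each $Q_i$. Set
\[
\Psi_{ij}(U)=h_i^dh_j^d\prod_{\alpha,\beta}\Bigl(U-\frac{r_{i\alpha}-r_{j\beta}}p\Bigr).
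\]
Locally on $X$, this is, up to sign, the resultant of $p^{-d}Q_j(\ts+pU')$ and $p^{-d}Q_i(\ts+pU'+pU)$ with respect to $U'$. So its coefficients are homogeneous elements of $R$ of degree at least $2cd$. Let $B\subseteq R$ be the $W$-algebra generated by the coefficients of all the $Q_i$ and $\Psi_{ij}$.

\smallskip
\textbf{Step 1. A function modulo $p$.}
The finitely many elements
\begin{equation}\label{functions}
h_i/h_j,\qquad\lambda r_{i\alpha},\qquad\lambda(r_{i\alpha}-r_{j\beta})/p
\end{equation}
define a map from $\Spec F_1$ to a product of projective lines over $B$. Let $\mathcal T$ be the normalization in $F_1$ of the closure of the image. It is proper over $B$.

Let $t$ be a point of $\mathcal T$ at which $p$ vanishes. Choose a discrete valuation $v$ of $F_1$ centered at $t$, with $v(p)=1$. An element of \eqref{functions} is regular at $t$ if and only if its valuation is nonnegative. Call $i$ \emph{admissible} at $t$ if all $h_j/h_i$ are regular at $t$. This means that $v(h_i)$ equals $\nu=\min_jv(h_j)$. Call two roots $r,r'$ \emph{equivalent} at $t$ if $\lambda(r-r')/p$ is regular at $t$.

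Every homogeneous $b\in B$ of degree $e$ satisfies both $v(b)\ge0$ and $v(b)\ge e(\nu-C)/c$. Hence the coefficients of $Q_i$ have valuation at least $\nu-C$, and those of $\Psi_{ij}$ have valuation at least $2d(\nu-C)$. For admissible $i$ and $j$, statement $(*)$ now gives the following.
\begin{itemize}
\item Fewer than $d/4$ of the elements $\lambda r_{i\alpha}$ fail to be regular at $t$.
\item Fewer than $d^2/4$ of the pairs $(r_{i\alpha},r_{j\beta})$ are inequivalent at $t$.
\end{itemize}
Taking $j=i$, we see that one equivalence class contains more than $3d/4$ roots of $Q_i$. Taking $j\ne i$, we see that this class is the same for all admissible $i$. We call it the \emph{majority} at $t$. For $r$ in the majority, $\lambda r$ is regular at $t$, and its class $\sigma_t\in\cO_{\mathcal T,t}/p$ does not depend on $r$.

At points near $t$, the index $i$ stays admissible and equivalent roots stay equivalent. So the majority at $t$ is contained in the majority at these points. The germs $\sigma_t$ therefore glue to a section $\sigma\in H^0(\mathcal T,\cO/p)$.

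\smallskip
\textbf{Step 2. Comparison with $s$.}
By Theorem \ref{bhatt}(2), there are a finite cover $\mathcal T_2\to\mathcal T$ and a global function $y$ on $\mathcal T_2$ which lifts $\sigma$. By properness, $y$ is integral over $B$.

Let $w'$ be any extension of $w$ to the function field of $\mathcal T_2$. It is nonnegative on $B$, so it has a center $t$ on $\mathcal T$. Take $i$ admissible at $t$, and apply $(*)$ to $h_i^{-1}p^{-d}Q_i(\ts+pU)$. We find that more than $3d/4$ roots $r$ of $Q_i$ satisfy $w'(\lambda r-\lambda\ts)\ge1$. One of them lies in the majority at $t$. Hence
\begin{equation}\label{close}
w'(y-\lambda\ts)\ge1\qquad\text{for every extension $w'$ of $w$}.
\end{equation}

\smallskip
\textbf{Step 3. Making the lift homogeneous.}
Let $W'$ be as in Definition \ref{def-lift}. The ring $R'=R\otimes_WW'$ is integrally closed in $F(\lambda)$, and $w$ extends uniquely to $F(\lambda)$. Let $\Theta\in R'[T]$ be the minimal polynomial of $y$ over $F(\lambda)$, and let $e$ be its degree. By \eqref{close}, the coefficients of $\Theta(\lambda\ts+pU)$ have $w$-valuation at least $e$. Since the special fiber of $X_{W'}$ is integral, they are divisible by $p^e$ wherever $\ts$ is defined.

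Give $T$ and $U$ degree $m$, and let $\Theta_0$ be the homogeneous component of $\Theta$ of degree $me$. It is monic of degree $e$ in $T$. The substitution $T\mapsto\lambda\ts+pU$ is homogeneous, so $p^{-e}\Theta_0(\lambda\ts+pU)$ is monic with regular coefficients. A root $s^+$ of $\Theta_0$ is a global section of the pullback of $\omega^m$ to a finite cover of $X_{W'}$. The element $(s^+-\lambda\ts)/p$ is locally integral, hence regular on that cover. This proves the theorem.
\end{proof}

\section{A vanishing theorem for cup products}

In this section, $p$ is odd. Let $\cY$ be a projective flat scheme over the ring of integers of a finite extension of $K$ in $\Kb$. Let $\cL$ be an ample line bundle on $\cY$, and let $N\ge1$ be an integer. Set $Y=\cY_{\Kb}$.

\subsection{Twisted sheaves}

We need fractional powers of $\cL$ whose denominator $N$ may be divisible by $p$.

\begin{definition}
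A line bundle of \emph{weight} $\ell\in\Z$ on a $Y$-scheme $U$ of finite type is a line bundle $M$ together with an isomorphism $M^N\cong\cL^\ell|_U$. We denote by $\cO^+(M)$ the sheaf on $U^{\ad}$ of those sections of $M$ whose $N$-th power lies in $\cL^\ell\otimes\cO^+$. It is an invertible $\cO^+$-module. If $U$ is open in $Z$, we write $\cO^+(M)_!$ for its extension by zero to $Z^{\ad}$.
\end{definition}

Let $\fo=\Z_p[\mu_N]\subset\cO_{\C}$, with uniformizer $\varpi$ and residue field $\kappa$.

\begin{construction}
An \emph{$\ell$-twisted sheaf} $\mathcal F$ on a $Y$-scheme $Z$ assigns a sheaf $\mathcal F_{\cR}$ of $\fo$-modules to each line bundle $\cR$ of weight one on an \'etale $Z$-scheme. The assignment is required to be functorial, and the automorphism $\zeta\in\mu_N$ of $\cR$ must act by $\zeta^{-\ell}$. Over an open set on which $\cL$ is trivialized, twisted sheaves are ordinary sheaves. Thus constructibility, the usual functors, and the middle perverse $t$-structure \cite{BBD} for $\fo/p^r$-coefficients carry over to them.

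The sheaves $\mathcal F_{\cR}\otimes_{\fo}\cO^+(\cR^\ell)$ glue to an ordinary sheaf $\mathcal F^+$ on $Z^{\ad}$. The functor $\mathcal F\mapsto\mathcal F^+$ is exact and commutes with tensor products and colimits. If $M$ has weight $\ell$, the $\mu_N$-torsors $\mathrm{Isom}(\cR^\ell,M)$ define an $\ell$-twisted local system $\mathbb L_M$ of rank one, and $\mathbb L_M^+=\cO^+(M)$.
\end{construction}

Theorem \ref{primitive} extends to constructible twisted torsion sheaves. That is, for proper $f$ the map
\begin{equation}\label{comparison}
(Rf_*\mathcal F)^+\longrightarrow Rf^{\ad}_*(\mathcal F^+)
\end{equation}
is an almost isomorphism. Indeed, the question is local on the target, and by d\'evissage we may assume $\varpi\mathcal F=0$. Then $\mathcal F^+$ is a natural direct summand of $\mathcal F\otimes_{\F_p}\cO^+/\varpi$. We conclude with the resolution
\begin{equation}\label{resolution}
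0\longrightarrow\cO^+/\varpi\xrightarrow{\,p/\varpi\,}\cO^+/p\xrightarrow{\,\varpi\,}\cO^+/p\xrightarrow{\,p/\varpi\,}\cdots.
\end{equation}

\begin{proposition}\label{vanishing}
Let $\mathcal K$ be a bounded constructible complex of $\ell$-twisted $\fo/p^r$-sheaves on $Y$.
\begin{enumerate}
\item If $\ell>0$ and $\mathcal K\in{}^pD^{\le0}$, then $H^i(Y^{\ad},\mathcal K^+)$ is almost zero for $i>0$.
\item If $\ell<0$ and $\mathcal K\in{}^pD^{\ge0}$, then $H^i(Y^{\ad},\mathcal K^+)$ is almost zero for $i<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By d\'evissage, it suffices to treat a constructible twisted $\kappa$-sheaf $\mathcal F$ whose support has dimension $d$, and to show that $H^i(Y^{\ad},\mathcal F^+)$ is almost zero for $i>d$. After enlarging the base ring, we replace $\cY$ by the closure of the support. Thus $\dim Y=d$.

Let $q=p^e$ with $1/q\le v(\varpi)$. The $q$-th power map $\cO^+/p^{1/q}\to\cO^+/p$ is an isomorphism, as one sees on stalks. Base change along it turns $\mathcal F^+/p^{1/q}$ into an $\cO^+/p$-module $\mathcal H_e$. This module is glued from the sheaves
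\[
\mathcal F^{(e)}_{\cR}\otimes_\kappa\cO^+(\cR^{q\ell})/p,
\]
where $(e)$ denotes base change by the $q$-th power map of $\kappa$. We can fix $q_0=p^{e_0}$ such that infinitely many $e$ satisfy $q\equiv q_0\bmod N$ and $e\equiv e_0\bmod[\kappa:\F_p]$. For these $e$, comparison of the gluing maps gives
\[
\mathcal H_e\cong\mathcal H_{e_0}\otimes\cL^{(q-q_0)\ell/N}.
\]

Locally on $\cY$, the sheaf $\mathcal H_{e_0}$ is a direct summand of $\mathcal F_{\cR}\otimes_{\F_p}\cO^+/p$. By Theorem \ref{acoh}, the sheaves $R^j\nu_*\mathcal H_{e_0}$ are almost coherent, and they are almost zero for $j>d$. Fix a rational $\varepsilon>0$. Approximate these sheaves by finitely presented ones and apply Serre vanishing. For all large $e$ as above and all $i>d$, we find that $p^\varepsilon$ kills $H^i(Y^{\ad},\mathcal H_e)$. Equivalently, $p^{\varepsilon/q}$ kills $H^i(Y^{\ad},\mathcal F^+/p^{1/q})$.

The sheaf $\mathcal F^+$ is flat over $\cO_{\C}/\varpi$. Its filtration by powers of $p^{1/q}$ has at most $q$ graded pieces isomorphic to $\mathcal F^+/p^{1/q}$, and one more piece which is killed by $p^{1/q}$. Hence $p^{\varepsilon+1/q}$ kills $H^i(Y^{\ad},\mathcal F^+)$. This proves (1).

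\smallskip
(2) Filter $\mathcal K$ by the complexes $\varinjlim_Z i_{Z*}Ri_Z^!\mathcal K$, where $Z$ runs over the closed subsets of dimension at most $d$. The $d$-th graded piece is the direct sum of the complexes $R\eta_*(\eta^!\mathcal K)$ over the points $\eta$ of dimension $d$. By the definition of ${}^pD^{\ge0}$, we have $\eta^!\mathcal K\in D^{\ge-d}$. Cohomology on $Y^{\ad}$ commutes with filtered colimits. It is therefore enough to prove that
\[
H^i(Y^{\ad},(R\eta_*\mathcal M)^+)\ \text{is almost zero for }i<d
\]
for every discrete Galois module $\mathcal M$ at $\eta$ which is killed by $\varpi$.

Such an $\mathcal M$ has a right resolution by direct sums of copies of the pushforward of $\kappa$ from the geometric point $\overline\eta$. So we may assume that $\mathcal M$ is this pushforward. Let $\mathcal Z$ be the closure of $\eta$ in $\cY$, after enlarging the base ring, and choose an $N$-th root $\cR$ of $\cL$ on a finite cover of $\mathcal Z$. Then $R\eta_*\mathcal M$ is the colimit of the pushforwards of $\kappa$ from the finite covers $Z'$ of $\mathcal Z_{\Kb}$. By \eqref{comparison} and \eqref{resolution}, it remains to show that
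\[
\varinjlim_{Z'}H^i(Z'^{\ad},\cR^\ell\otimes\cO^+/p)
\]
is almost zero for $i<d$.

For an affine open subset $\Spec B$ of $\mathcal Z^+$, the $p$-adic completion of $B$ is perfectoid. Its adic generic fiber is the limit of the corresponding affinoids in the $Z'^{\ad}$. By \cite[Proposition 7.13 and Theorem 7.17]{Sch12}, the colimit of the cohomology of $\cO^+/p$ on these affinoids is almost $B/p$, placed in degree zero. The group above is thus almost isomorphic to $H^i(\mathcal Z^+,\cR^\ell/p)$. This vanishes for $i<d$ by Theorem \ref{bhatt}(1).
\end{proof}

\subsection{Cup products}

The next theorem imposes no condition on the dimensions of the fibers of $f$.

\begin{theorem}\label{cup}
Let $f\colon Z\to Y$ be proper. Let $M$ be a line bundle of weight $\ell$ on an open subset $U\subseteq Z$, and let $M'$ be one of weight $\ell'$ on an open subset $V\subseteq Y$. Assume that $\ell<0<\ell+\ell'$. Then for all $i\ge0$ and $r\ge1$ the cup product
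\begin{multline*}
H^i(Z^{\ad},\cO^+(M)_!/p^r)\times H^1(Y^{\ad},\cO^+(M')_!/p^r)\\
\longrightarrow H^{i+1}(Z^{\ad},\cO^+(M\otimes f^*M')_!/p^r)
\end{multline*}
has almost zero image. Here $M\otimes f^*M'$ is defined on $U\cap f^{-1}V$.
\end{theorem}

\begin{proof}
Let $\mathcal E$ and $\mathcal F$ be the extensions by zero of $\mathbb L_M/p^r$ and $\mathbb L_{M'}/p^r$, and set $\mathcal K=Rf_*\mathcal E$. By \eqref{comparison}, the first factor is almost $H^i(Y^{\ad},\mathcal K^+)$. By Proposition \ref{vanishing}(2), the group $H^i(Y^{\ad},({}^p\tau_{>i}\mathcal K)^+)$ is almost zero. Hence $H^i(Y^{\ad},({}^p\tau_{\le i}\mathcal K)^+)$ almost surjects onto the first factor. On classes coming from this group, the cup product factors through
\[
H^{i+1}\bigl(Y^{\ad},({}^p\tau_{\le i}\mathcal K\otimes_{\fo/p^r}\mathcal F)^+\bigr).
\]
Since $\mathcal F$ is flat over $\fo/p^r$, tensoring with it does not enlarge the supports of cohomology sheaves. So the complex ${}^p\tau_{\le i}\mathcal K\otimes\mathcal F$ lies in ${}^pD^{\le i}$. It is $(\ell+\ell')$-twisted, and the displayed group is almost zero by Proposition \ref{vanishing}(1).
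\end{proof}

\section{Descent and invariance of plurigenera}

\subsection{The Hodge--Tate class}

We write $X^{\ad}$ for $(X_{\Kb})^{\ad}$. The following proposition is the step that requires an unramified base.

\begin{proposition}\label{HT}
Assume $p>n$, and let $r\ge1$. There is a class $\gamma\in H^n(X^{\ad},\omega^{-1}\otimes\cO^+/p^r)$ such that, for every $m$, the kernel of
\[
H^1(X,\omega^m/p^r)\otimes_W\cO_{\C}\xrightarrow{\ \gamma\,\cup\ }H^{n+1}(X^{\ad},\omega^{m-1}\otimes\cO^+/p^r)
\]
is killed by $p^t$ for every $t>n/(p-1)$.
\end{proposition}

\begin{proof}
Let $\mathfrak X$ be the $p$-adic completion of $X_{\cO_{\C}}$. Let $\mathcal A=R\nu_*\widehat{\cO}^+$ be the pushforward to $\mathfrak X$ from the pro-\'etale site of its generic fiber, and set $\widetilde\Omega=L\eta_{\zeta_p-1}\mathcal A$. We trivialize all Breuil--Kisin twists. The following facts are in \cite[Lemma 6.9 and \S8]{BMS}.
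\begin{enumerate}
\item[(i)] The cohomology algebra of $\widetilde\Omega$ is the exterior algebra $\Omega^*_{\mathfrak X/\cO_{\C}}$. The map $\tau_{\le n}\mathcal A\to\mathcal A$ is an almost isomorphism.
\item[(ii)] There are maps $\widetilde\Omega\to\tau_{\le n}\mathcal A\to\widetilde\Omega$ whose composite is $(\zeta_p-1)^n$. The resulting map $\widetilde\Omega\to\mathcal A$ is multiplicative.
\item[(iii)] There is a natural map $\widehat L_{\mathfrak X/\Z_p}[-1]\to\mathcal A$. Locally it factors through an isomorphism onto $\tau_{\le1}\widetilde\Omega$.
\end{enumerate}

Since $k$ is perfect, the completed cotangent complex of $X$ over $\Z_p$ is the completion of $\Omega^1_{X/W}$. So (iii) gives a map $\Omega^1_{\mathfrak X/\cO_{\C}}[-1]\to\mathcal A$. Locally this factors through a map to $\widetilde\Omega$ which is an isomorphism on $\mathcal H^1$. Take its $n$-fold product and compose with the antisymmetrization $\omega\to(\Omega^1)^{\otimes n}$, divided by $n!$. We obtain a map
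\[
\gamma\colon\omega_{\mathfrak X}[-n]\longrightarrow\tau_{\le n}\mathcal A.
\]
Its composite with $\tau_{\le n}\mathcal A\to\widetilde\Omega\to\omega_{\mathfrak X}[-n]$ is an endomorphism of a line bundle, so it can be computed locally. By (i) and (ii), it is $(\zeta_p-1)^n$ up to a unit.

By adjunction and reduction modulo $p^r$, the map $\gamma$ defines a class as in the statement. After tensoring with $\omega^{m-1}/p^r$, it induces the cup product with this class. The proposition follows, because $v(\zeta_p-1)=1/(p-1)$.
\end{proof}

\subsection{The proof of the descent theorem}

\begin{theorem}\label{descent}
Let $m\ge2$ and $s\in H^0(X_k,\omega^m)$. Suppose that $\lambda s$ lifts to a finite cover, where $\lambda\in\cO_{\Kb}$ and $v(\lambda)+(n+1)/(p-1)<1$. Then $s$ lifts to $H^0(X,\omega^m)$.
\end{theorem}

\begin{proof}
The hypothesis forces $p\ge n+3$. We may assume $s\ne0$. Take $\pi\colon X_1\to X_{W'}$ and $s^+$ as in Definition \ref{def-lift}. Then $s^+\ne0$, since $v(\lambda)<1$. Enlarging the cover, we may assume that it is generically Galois, with group $G$.

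\smallskip
\textbf{Step 1. A pluricanonical map.}
The sections $gs^+$ and $(gs^+-g's^+)/p$, for $g,g'\in G$, form a finite $G$-stable subset of $H^0(X_1,\pi^*\omega^m)$. Let $\mathcal Z_1$ be the normalized blow-up of their base ideal. Let $f_1\colon\mathcal Z_1\to\cY_1$ be the Stein factorization of the morphism that they define. There is a $G$-linearized ample line bundle $\cN$ on $\cY_1$, with an equivariant injection of $f_1^*\cN$ into the pullback of $\omega^m$. By construction,
\begin{equation}\label{invariant}
s^+\in H^0(\cY_1,\cN),\qquad gs^+-s^+\in pH^0(\cY_1,\cN)\quad(g\in G).
\end{equation}

Set $\mathcal Z=\mathcal Z_1/G$ and $\cY=\cY_1/G$. We have projective morphisms $a\colon\mathcal Z\to X_{W'}$ and $f\colon\mathcal Z\to\cY$, and $a$ is birational. Locally on $\cY$, the product of the translates of a generator of $\cN$ is an invariant generator of $\cN^{|G|}$. So $\cN^{|G|}$ descends to an ample line bundle $\cL$ on $\cY$. With $N=m|G|$, we have
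\[
f^*\cL=a^*\omega^N(-D)
\]
for an effective Cartier divisor $D$ on $\mathcal Z$.

Let $Z$, $Y$ and $Y_1$ be the base changes to $\Kb$ over $W'$. We apply Section 4 to $(\cY,\cL,N)$. The bundle $M=a^*\omega^{-1}$ on $U=Z\setminus D$ has weight $-1$. Let $V\subseteq Y$ be the open set over which all stabilizers in $G$ act trivially on the fibers of $\cN$. Over $V$, the bundle $\cN$ descends to a line bundle $M'$ of weight $m$.

Since $D$ is effective and $m\ge2$, there are natural maps of sheaves on $Z^{\ad}$:
\begin{align}
a^*\omega^{-1}\otimes\cO^+/p^r&\longrightarrow\cO^+(M)_!/p^r,\label{m1}\\
\cO^+(f^*M')_!/p^r&\longrightarrow a^*\omega^m\otimes\cO^+/p^r,\label{m2}\\
\cO^+(M\otimes f^*M')_!/p^r&\longrightarrow a^*\omega^{m-1}\otimes\cO^+/p^r.\label{m3}
\end{align}
In terms of a local equation $u$ of $D$, they are multiplication by $u^{1/N}$, $u^{m/N}$ and $u^{(m-1)/N}$. The first vanishes on the neighborhood $|u|\le|p|^{rN}$ of $D$, which is why it lands in the extension by zero. Applying \eqref{m1}, multiplying by a section of $\cO^+(f^*M')_!/p^r$, and then applying \eqref{m3} is the same as multiplying by the image of that section under \eqref{m2}. This is clear on $U$, and both maps vanish at the points of $D$.

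\smallskip
\textbf{Step 2. The form comes from $Y$.}
Let $\pi_Y\colon Y_1\to Y$ be the quotient map, and consider
\[
\cO^+(M')_!/p\longrightarrow\bigl(\pi^{\ad}_{Y*}(\cN\otimes\cO^+/p)\bigr)^G.
\]
This is an isomorphism at geometric points of $V$. At any other point, the source is zero, and some element of a stabilizer acts on the fiber of $\cN$ by a root of unity $\zeta\ne1$. The stalk of the target is then killed by $\zeta-1$, which divides $\zeta_p-1$. So the map is injective, and its cokernel is killed by $\zeta_p-1$.

By \eqref{invariant}, the reduction of $(\zeta_p-1)s^+$ therefore comes from a section
\[
\sigma\in H^0(Y^{\ad},\cO^+(M')_!/p).
\]
The image of $f^*\sigma$ under \eqref{m2} is $(\zeta_p-1)\lambda\,a^*s$. This can be checked after pullback to $\mathcal Z_1$, where it is the defining property of $s^+$.

\smallskip
\textbf{Step 3. The obstruction vanishes.}
Fix $r\ge1$. For a $p$-torsion-free sheaf $\mathcal G$, let $\beta_r\colon H^0(\mathcal G/p)\to H^1(\mathcal G/p^r)$ be the boundary map of
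\[
0\longrightarrow\mathcal G/p^r\xrightarrow{\ p\ }\mathcal G/p^{r+1}\longrightarrow\mathcal G/p\longrightarrow0.
\]
Take $\gamma$ as in Proposition \ref{HT}. Apply Theorem \ref{cup} to the image of $a^*\gamma$ under \eqref{m1} and to $\beta_r(\sigma)$. The weights are $\ell=-1$ and $\ell+\ell'=m-1>0$. Now push the product forward by \eqref{m3}. By Steps 1 and 2, the class
\[
(\zeta_p-1)\lambda\cdot a^*\bigl(\gamma\cup\beta_r(s)\bigr)\in H^{n+1}(Z^{\ad},a^*\omega^{m-1}\otimes\cO^+/p^r)
\]
is almost zero.

The map $a^*$ is almost injective. Indeed, $X_{\Kb}$ is smooth, so the trace map of a resolution of $Z$ splits $\Z/p^r\to Ra_*\Z/p^r$. By Theorem \ref{primitive}, the map $\cO^+/p^r\to Ra^{\ad}_*\cO^+/p^r$ is then almost split as a map of $\cO^+$-modules.

By Proposition \ref{HT}, the element $\beta_r(s)\otimes1$ of $H^1(X,\omega^m/p^r)\otimes_W\cO_{\C}$ is killed by $p^t$ whenever $t>v(\lambda)+(n+1)/(p-1)$. We can take $t<1$. If $\beta_r(s)$ were nonzero, its annihilator would lie in $pW$. By flatness, the annihilator of $\beta_r(s)\otimes1$ would then lie in $p\cO_{\C}$. Hence $\beta_r(s)=0$.

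Finally, $\beta_r(s)$ is the image of the obstruction in $H^1(X,\omega^m)$ to lifting $s$. This obstruction is therefore divisible by $p^r$ for every $r$. Since $H^1(X,\omega^m)$ is a finitely generated $W$-module, it is zero.
\end{proof}

\begin{theorem}[Theorem \ref{A}]\label{main}
Let $k$ be a perfect field of characteristic $p\ge n+3$. Let $X$ be a smooth projective $W(k)$-scheme with geometrically connected fibers of dimension $n$, one of which is of general type. Then $H^0(X,\omega^m)\to H^0(X_k,\omega^m)$ is surjective for every $m\ge2$.
\end{theorem}

\begin{proof}
The case $n=0$ is trivial. By flat base change, we may assume that $k$ is algebraically closed. By Proposition \ref{volume}, the generic fiber is of general type. Since $(n+1)/(p-1)<1$, we can choose $\lambda\in\cO_{\Kb}$ with
\[
0<v(\lambda)<1-\frac{n+1}{p-1}.
\]
Let $s\in H^0(X_k,\omega^m)$. By Theorem \ref{cover}, $\lambda s$ lifts to a finite cover. By Theorem \ref{descent}, $s$ lifts to $X$.
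\end{proof}

\end{document}
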